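\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\avg}[1]{\left\langle #1\right\rangle}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\EE}{\mathcal E}
\newcommand{\HH}{\mathcal H}
\newcommand{\CC}{\mathcal C}
\newcommand{\II}{\mathcal I}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\TT}{\mathcal T}
\newcommand{\XX}{\mathbf X}
\newcommand{\one}{\mathbf 1}
\newcommand{\les}{\lesssim}
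\newcommand{\tth}{\tilde\theta}
\renewcommand{\div}{\operatorname{div}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}

\title{\bf Taylor relaxation in the ideal limit of MHD}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We exhibit solutions of the unforced viscous and resistive magneto-hydrodynamic (MHD) equations which relax, in a time independent of the resistivity, to a state arbitrarily close to a minimizer of the magnetic energy at fixed helicity. The initial data are fixed, can be taken H\"older continuous with every exponent below one, and may carry an arbitrarily large excess of energy. This excess is dissipated in the ideal limit, while the magnetic helicity is nonzero and conserved. The viscosity equals the resistivity and tends to zero without passing to a subsequence. The solutions are independent of one coordinate, and are built on an Alfv\'enic state whose magnetic surfaces all meet a stagnation set of positive measure.
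\end{abstract}

\section{Introduction}

This paper concerns the limit $\nu\to0$ in the incompressible MHD system
\begin{subequations}\label{eq:MHD}
\begin{align}
&\partial_t u+(u\cdot\nabla)u-(B\cdot\nabla)B+\nabla p=\nu\Delta u\\
&\partial_t B+(u\cdot\nabla)B-(B\cdot\nabla)u=\nu\Delta B\\
&\div u=\div B=0
\end{align}
\end{subequations}
for fields of zero mean on $\T^3=[-\pi,\pi]^3$. There is no external force, and the resistivity is equal to the viscosity. The case $\nu=0$ is ideal MHD. For the Leray--Hopf theory of \eqref{eq:MHD} see~\cite{ST}.

\subsection{Conservation laws and Woltjer states}
The total energy $\EE=\frac12\norm{u}_{L^2}^2+\frac12\norm{B}_{L^2}^2$ and the magnetic helicity $\HH(B)=\int B\cdot\curl(-\Delta)^{-1}B\,dx$ of a smooth solution obey
\begin{equation}\label{eq:balance}
\frac{d}{dt}\EE=-\nu\norm{\nabla u}_{L^2}^2-\nu\norm{\nabla B}_{L^2}^2,\qquad \frac{d}{dt}\HH(B)=-2\nu\int_{\T^3}B\cdot\curl B\,dx .
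\end{equation}
On divergence free fields of zero mean, $\curl$ has no spectrum in $(-1,1)$. Therefore
\begin{equation}\label{eq:woltjer}
|\HH(B)|\le\norm{B}_{L^2}^2 .
\end{equation}
For positive helicity, equality holds exactly when $\curl B=B$. These minimizers of the magnetic energy at fixed helicity are the \emph{Woltjer states}~\cite{Woltjer}. The one we shall use is
\begin{equation}\label{eq:W}
W=\tfrac14\big(2\sin x_2,\,-\sin x_1,\,-\cos x_1-2\cos x_2\big).
\end{equation}

\subsection{Taylor's theory and earlier work}
Taylor's theory of plasma relaxation~\cite{Taylor} makes two assertions about small resistivity. The first is that the magnetic helicity is conserved. This is a theorem of Faraco and Lindberg~\cite{FL}. Beekie, Buckmaster and Vicol~\cite{BBV} showed that finite energy weak solutions of ideal MHD need not conserve helicity. So conservation is a property of the limit $\nu\to0$, and cannot be read off from the limiting equations.

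The second assertion is that \emph{the magnetic energy falls to the minimum allowed by \eqref{eq:woltjer}}, long before the resistive time $\nu^{-1}$. Simulations indicate that the rate of dissipation does not vanish with $\nu$~\cite{MP,DA}. The rigorous results in this direction concern the ideal equations. Weak solutions which conserve a nonzero helicity but not the energy were constructed in $L^\infty$ by Faraco, Lindberg and Sz\'ekelyhidi~\cite{FLS}, in a H\"older class by Enciso, Pe\~nafiel-Tom\'as and Peralta-Salas~\cite{EPP}, and in $C^\alpha$ for every $\alpha<1/3$ by Giardi and Sz\'ekelyhidi~\cite{GS}. They come from convex integration and are not known to be limits of solutions of \eqref{eq:MHD}. For \eqref{eq:MHD} itself, the classical mechanism of phase mixing~\cite{HP} needs a time of order $\nu^{-1/3}$. We know of no earlier example in which relaxation has been proved to take place in a time independent of $\nu$.

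Much is known about anomalous dissipation for passive scalars with a prescribed drift, see for instance~\cite{DEIJ,AV,HR}. Through a body force, such examples have been transferred to the Navier--Stokes equations~\cite{BDL}. The closest work to ours is that of Johansson and Sorella~\cite{JS}. They construct an autonomous H\"older field on $\T^2$ which dissipates part of the energy of a particular datum, along a sequence of diffusivities. They ask whether one can do this for every datum that is not a steady state. Such a field must violate the weak Sard property of Alberti, Bianchini and Crippa~\cite{ABC}, but this alone is not enough~\cite{Pap}.

\subsection{Results and new ideas}

\begin{theorem}[\bf Main result]\label{thm:main}
For every $\eps>0$ there is a divergence free field $W_\eps\in\bigcap_{\alpha<1}C^\alpha(\T^3)$ of zero mean, with $\norm{W_\eps-W}_{L^2}\le\eps$, which has the following property. Let $b=b(x_1,x_2)$ be any bounded function which is odd in $x_1$, and let
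\begin{equation}\label{eq:data}
u_0=W_\eps-b\,e_3,\qquad B_0=W_\eps+b\,e_3 .
\end{equation}
For each $\nu>0$ the system \eqref{eq:MHD} has a unique Leray--Hopf solution $(u^\nu,B^\nu)$ with these data. It is smooth for $t>0$, and the following hold.
\begin{enumerate}[\rm(i)]
\item {\rm(Relaxation.)} For every $\delta>0$ there are $T,c,\nu_0>0$ such that
\[
\norm{u^\nu(t)-W_\eps}_{L^2}+\norm{B^\nu(t)-W_\eps}_{L^2}\le\delta\qquad\text{whenever }\nu\le\nu_0\text{ and }T\le t\le c/\nu .
\]
\item {\rm(Helicity.)} We have $|\HH(B^\nu(t))-\HH(W_\eps)|\le C\sqrt{\nu t}$ with $C$ independent of $\nu$ and $t$, and
\[
0\le\norm{W_\eps}_{L^2}^2-\HH(W_\eps)\le2\eps^2 .
\]
\item {\rm(Dissipation.)} The Ohmic dissipation satisfies
\[
\lim_{T\to\infty}\limsup_{\nu\to0}\Big|\nu\int_0^T\norm{\nabla B^\nu}_{L^2}^2dt-\tfrac12\norm{b}_{L^2}^2\Big|=0,
\]
and the same is true with $u^\nu$ in place of $B^\nu$.
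\end{enumerate}
\end{theorem}

The initial magnetic energy is $\frac12\norm{W_\eps}_{L^2}^2+\frac12\norm b_{L^2}^2$, and $b$ can be as large as we like. The theorem says that in the ideal limit this energy falls to within $\eps^2$ of the Woltjer minimum, and stays there for a time of order $\nu^{-1}$. Both of Taylor's assertions therefore hold for these data. The convergence in (i) is strong, so the energy is turned into heat rather than stored at small scales. If $b$ has zero mean but is not odd, everything except its average over the magnetic surfaces is dissipated (Remark~\ref{rem:general}).

The regularity cannot be improved within this class of data. If $W_\eps$ is replaced by a Lipschitz field independent of $x_3$, such as $W$ itself, then no energy is lost as $\nu\to0$ on any bounded time interval (Remark~\ref{rem:lip}). Thus relaxation is switched on by an arbitrarily small perturbation of smooth data for which it does not occur.

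The theorem has limitations. We use the equality of viscosity and resistivity, and the solutions do not depend on $x_3$. The relaxed state carries the aligned flow $u=B$, as in the dynamic alignment scenario of~\cite{DMV}. The magnetic surfaces are not destroyed, so we do not show that the total helicity is the only constraint to survive. Finally, we obtain no bound on $T$ in terms of $\delta$.

The proof has three ingredients. The first is an exact reduction. It is classical that any field with $u=B$ is a steady state of ideal MHD, and it is familiar in the physics literature that slow waves are passively mixed by Alfv\'en waves~\cite{LG}. For \eqref{eq:data} this holds exactly: $u_3-B_3$ is a passive scalar, and its drift is the heat flow of a planar field which we are free to choose. No force is needed to sustain the drift.

The second is the choice of this field. Its stream function is $f(x_1)+2f(x_2)$, a variant of a well-known counterexample to Sard's theorem~\cite{Grin} in which the critical set $K$ has positive measure, as in~\cite{ABC,JS}. Every streamline meets $K$. We do not follow trajectories or build approximate solutions. In the spirit of~\cite{CKRZ}, we study a long time window in which little energy is dissipated. In such a window the scalar is nearly constant on the diffusive scale. It then cannot change in time on $K$. We show that it must also take the same value on $K$ as along the streamline passing through, even though the flow splits through an unbounded number of generations on the way. Together these facts force the scalar to be steady.

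The third ingredient deals with the heat flow of the drift, which is not a small perturbation at the scales that matter. We undo it by a bi-Lipschitz change of variables.

\section{Outline of the paper}\label{sec:outline}

In the Els\"asser variables $z^\pm=u\pm B$, the system \eqref{eq:MHD} reads
\begin{equation}\label{eq:els}
\partial_tz^\pm+(z^\mp\cdot\nabla)z^\pm+\nabla p=\nu\Delta z^\pm,\qquad\div z^\pm=0 .
\end{equation}
If the fields depend only on $(x,y)=(x_1,x_2)$ and $z^-=\theta e_3$, then $(z^-\cdot\nabla)z^+=0$. We may then take $p=0$, and \eqref{eq:els} becomes
\begin{equation}\label{eq:reduced}
z^+(t)=e^{\nu t\Delta}z_0^+,\qquad\partial_t\theta+z^+\cdot\nabla\theta=\nu\Delta\theta .
\end{equation}

We now describe the planar part of $z_0^+$. Let $\II_0=\{[0,1]\}$, and obtain $\II_{k+1}$ by removing the open middle half of each interval in $\II_k$. The removed intervals are the \emph{gaps of generation $k$}. The family $\II_k$ has $2^k$ intervals of length $4^{-k}$, and what remains in the end is a Cantor set $\CC$.

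\begin{definition}[\bf Admissible profile]\label{def:adm}
Let $f\colon[0,\pi]\to[0,1]$ be an increasing $C^1$ bijection. Put $E=f^{-1}(\CC)$ and $\tilde I=f^{-1}(I)$, and call the preimage of a gap a gap of the same generation. We say that $f$ is \emph{admissible} if $f'=0$ on $E$ and there are $k_0\ge1$ and $\lambda,c>0$ such that:
\begin{enumerate}[\rm(a)]
\item $|\tilde I|=\lambda2^{-k}(1+\frac1{k+1})$ for all $I\in\II_k$ with $k\ge k_0$;
\item $f'=2\lambda^{-2}(k+1)^2(k+2)^2\dist(\cdot,E)$ on each gap of generation $k\ge k_0$;
\item on each gap of generation less than $k_0$, $f'$ is Lipschitz and $f'\ge c\dist(\cdot,E)$.
\end{enumerate}
\end{definition}

Admissible profiles are constructed in Appendix~\ref{app}. We extend $f$ to an even $2\pi$-periodic function. On a gap of generation $k\ge k_0$, $f'$ is a tent of slope $O(k^4)$ and width $O(2^{-k})$, so $f'\in C^\alpha$ for all $\alpha<1$. By (a),
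\begin{equation}\label{eq:Emeas}
|E\cap\tilde I|=\lambda2^{-k}\qquad\text{for }I\in\II_k,\ k\ge k_0 .
\end{equation}
Set
\[
\psi(x,y)=f(x)+2f(y),\qquad v=(\partial_y\psi,-\partial_x\psi)=(2f'(y),-f'(x)) .
\]
The \emph{stagnation set} $K=\{v=0\}$ consists of $E\times E$ and its reflections in the other three quadrants of $\T^2$. Up to a null set, $\T^2$ is the union of four \emph{cells}
\[
\{0<\psi<1\},\qquad\{1<\psi<2,\ y>0\},\qquad\{1<\psi<2,\ y<0\},\qquad\{2<\psi<3\},
\]
in each of which the level sets of $\psi$ are connected. A \emph{flux function} is an element of $L^2(\T^2)$ which on each cell is a function of $\psi$. We write $\Pi$ for the orthogonal projection onto flux functions. It is a conditional expectation, so it preserves $L^\infty$.

For $\ell>0$ let $\psi_\ell=e^{\ell^2\Delta}\psi$ and $v_\ell=e^{\ell^2\Delta}v$.

\begin{proposition}[\bf Relaxation of the scalar]\label{prop:main}
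Let $f$ be admissible, let $\theta_0\in L^\infty(\T^2)$, and let $\theta^\nu$ solve
\begin{equation}\label{eq:scalar}
\partial_t\theta+v_{\sqrt{\nu t}}\cdot\nabla\theta=\nu\Delta\theta,\qquad\theta(0)=\theta_0 .
\end{equation}
Then
\[
\lim_{t\to\infty}\limsup_{\nu\to0}\norm{\theta^\nu(t)-\Pi\theta_0}_{L^2}=0 .
\]
\end{proposition}

Sections~\ref{sec:geom}--\ref{sec:relax} prove Proposition~\ref{prop:main}, and Theorem~\ref{thm:main} is deduced in Section~\ref{sec:final}. Until then $f$ is fixed and implicit constants may depend on it. We write $\norm\cdot_r$ for the spatial $L^r$ norm, and
\[
L_k=2^{-k}/\ell
\]
for the size of generation $k$ relative to the diffusive length $\ell$. A sum over $k$ of a negative power of $L_k$ is geometric, and is comparable to its last term.

\section{Geometry of the field}\label{sec:geom}

\subsection{Flux coordinates}
In the first quadrant, the coordinates $p=f(x)$, $q=f(y)$ turn $\psi$ into the linear function $a=p+2q$. Let $\QQ_k$ be the family of the $4^k$ squares $Q=I\times I'$ with $I,I'\in\II_k$, and put $\tilde Q=\tilde I\times\tilde I'$. The interval $a(Q)$ has length $3\cdot4^{-k}$. The four children $Q'\in\QQ_{k+1}$ of $Q$ are shifted in $a$ by $0,\frac34,\frac64,\frac94$ times $4^{-k}$. Hence
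\begin{equation}\label{eq:tiling}
\text{the four intervals $a(Q')$ tile $a(Q)$.}
\end{equation}

\begin{lemma}\label{lem:flux}
\begin{enumerate}[\rm(a)]
\item The image under $\psi$ of Lebesgue measure on $E\times E$ is $\frac{\lambda^2}3\,da$ on $[0,3]$. The image of Lebesgue measure on $\T^2$ is absolutely continuous. A flux function which vanishes on $K$ is zero.
\item Let $g\in L^\infty(\T^2)$ satisfy $\int g\,v\cdot\nabla\phi=0$ for all $\phi\in C^1(\T^2)$. Then $g$ agrees with a bounded flux function almost everywhere outside $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The level sets of $\psi$ are null, since $f$ is strictly monotone on $[0,\pi]$. By \eqref{eq:Emeas} we have $|K\cap\tilde Q|=\lambda^24^{-k}=\frac{\lambda^2}3|a(Q)|$ for $Q\in\QQ_k$, $k\ge k_0$. With \eqref{eq:tiling} this gives the first claim. The second follows because $\nabla\psi\neq0$ outside $K$, and the third follows from the first two.

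(b) On the half torus $\T\times(0,\pi)$ the map $(x,y)\mapsto(x,\psi)$ is injective and $C^1$, with Jacobian $2f'(y)$. For $\phi=\varphi(x,\psi)$ we have $v\cdot\nabla\phi=2f'(y)\partial_x\varphi$. So in the variables $(x,a)$ the $x$-derivative of $g$ vanishes. The part of a level set lying in this half torus and in a given cell is connected. Hence in that region $g$ is a function of $\psi$, almost everywhere on $\{f'(y)\ne0\}$.

The same argument applies to $\T\times(-\pi,0)$. With the roles of $x$ and $y$ exchanged, it applies to $(0,\pi)\times\T$ and $(-\pi,0)\times\T$. Two half tori which meet in a quadrant give the same function of $\psi$ there, because $\{f'(x)f'(y)\neq0\}$ has full measure in the flux coordinates of the quadrant.
\end{proof}

\subsection{Estimates for the smoothed profile}
Let $F=e^{\ell^2\partial_x^2}f$, so that $\psi_\ell=F(x)+2F(y)$. The derivative $F'$ is bounded uniformly in $\ell$. It vanishes at $0$ and $\pi$, and is positive on $(0,\pi)$ by the maximum principle.

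\begin{lemma}\label{lem:growth}
If $r\ge\ell$ and $[x,x+r]\subset[0,\pi]$, then $F(x+r)-F(x)\gtrsim r^2$.
\end{lemma}

\begin{proof}
First, $\int_Uf'\gtrsim|U|^2$ for every interval $U\subset[0,\pi]$. If the middle third of $U$ misses $E$, this follows from $f'\gtrsim\dist(\cdot,E)$. Otherwise $U$ contains some $\tilde I$ with $I\in\II_k$ and $2^{-k}\gtrsim|U|$, and $\int_{\tilde I}f'=4^{-k}$.

Now let $m(\tau)=\int_x^{x+r}(e^{\tau\partial^2}f')(s)\sin\frac{\pi(s-x)}r\,ds$. Integrate by parts twice. The boundary terms are nonnegative, so $m'\ge-\pi^2r^{-2}m$. Thus $F(x+r)-F(x)\ge m(\ell^2)\ge e^{-\pi^2}m(0)\gtrsim r^2$.
\end{proof}

There is no matching upper bound next to a gap of early generation, so we discard the intervals which are too close to one. For $M\ge1$, call $I\in\II_k$ \emph{$M$-tame} if
\begin{equation}\label{eq:tame}
|f(x)-f(x')|\le M4^{-k}\big(1+2^k|x-x'|\big)^4\qquad\text{for all }x\in\tilde I,\ x'\in\R .
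\end{equation}
Let $I^+$ be the interval with the same center as $I$ and three times its length. For fixed $k$ the intervals $I^+$ have disjoint interiors. Put $U_I=\{x\in[0,\pi]:F(x)\in I^+\}$.

\begin{lemma}\label{lem:tame}
Let $k\ge k_0$ and $M\ge1$.
\begin{enumerate}[\rm(a)]
\item All but $O(2^kM^{-1/2})$ of the intervals in $\II_k$ are $M$-tame.
\item Let $L_k\ge1$ and let $I\in\II_k$ be $M$-tame. Then $|F'|\les M4^{-k}/\ell$ within distance $\ell$ of $\tilde I$. The interval $U_I$ has length $O(2^{-k})$ and lies within distance $O(M^{1/2}2^{-k})$ of $\tilde I$. On $U_I$ we have $F'\les M^34^{-k}/\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Suppose \eqref{eq:tame} fails at $x,x'$. By symmetry we may take $x'\in[0,\pi]$. Choose $m\ge0$ with $2^m\le1+2^k|x-x'|<2^{m+1}$, and let $i$ be the least integer with $4^{-i}\le M4^{-k}16^m$. Then $1\le i\le k$ and $2^i\le2^{k+1}M^{-1/2}4^{-m}$.

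Since $|f(x)-f(x')|>4^{-i}$, one of the $2^{i+1}$ endpoints of the intervals of generation $i$ lies between $x$ and $x'$. Each endpoint is within distance $2^{m+1-k}$ of at most $O(2^m)$ of the intervals $\tilde I$. So the number of exceptions is at most a constant times $\sum_m2^kM^{-1/2}2^{-m}$.

(b) Let $x_0\in\tilde I$. Integrating \eqref{eq:tame} against the heat kernel and its derivative, and using $\ell\le2^{-k}$, we get
\begin{equation}\label{eq:tame2}
|F(x)-f(x_0)|+\ell|F'(x)|\les M4^{-k}\big(1+2^k|x-x_0|\big)^4 .
\end{equation}
This gives the first claim. The bound on $|U_I|$ follows from Lemma~\ref{lem:growth}. If $x\in U_I$, then \eqref{eq:tame2} at $x_0$ gives $|F(x)-F(x_0)|\les M4^{-k}$. By Lemma~\ref{lem:growth}, $|x-x_0|\les M^{1/2}2^{-k}$. Inserting this in \eqref{eq:tame2} gives the last claim.
\end{proof}

\section{Almost steady sequences}\label{sec:steady}

Fix a sequence $\ell=\ell_j\to0$. All limits in this section are taken as $j\to\infty$.

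\begin{definition}\label{def:steady}
A sequence $g_j\in C^\infty(\T^2)$ is \emph{almost steady} if it is bounded in $L^\infty$ and
\begin{equation}\label{eq:steady}
v_\ell\cdot\nabla g_j=\div R_j+S_j\qquad\text{with}\qquad\ell\norm{\nabla g_j}_2+\ell^{-1}\norm{R_j}_2+\norm{S_j}_1\to0 .
\end{equation}
\end{definition}

Sums of almost steady sequences are almost steady. So are products, since $g\div R=\div(gR)-R\cdot\nabla g$.

The equation $v\cdot\nabla g=0$ says nothing about the values of $g$ on $K$. The next result shows that for limits of almost steady sequences these values are nevertheless determined.

\begin{proposition}[\bf Contact with the stagnation set]\label{prop:contact}
Every weak-$*$ limit point of an almost steady sequence is a flux function.
\end{proposition}

\begin{proof}
Pass to a subsequence with $g_j\overset{*}{\rightharpoonup}g$, and assume $|g_j|\le1$. Since $v_\ell\to v$ uniformly, Lemma~\ref{lem:flux}(b) applies to $g$. Reflections only change the sign of $v_\ell$, so it is enough to work in the first quadrant. There $g=\bar g(\psi)$ outside $K$, for a bounded function $\bar g$ on $[0,3]$. We shall prove that
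\begin{equation}\label{eq:goal}
\int_{a(Q_*)}\bar g\,da=\frac3{\lambda^2}\int_{K\cap\tilde Q_*}g
\end{equation}
for every $Q_*\in\QQ_m$, $m\ge k_0$, which does not touch the boundary of $[0,1]^2$. The sets $K\cap\tilde Q_*$ generate the Borel subsets of $E\times E$ up to null sets. So by Lemma~\ref{lem:flux}(a), \eqref{eq:goal} gives $g=\bar g(\psi)$ on $E\times E$, as required.

\smallskip\noindent\emph{Step 1: cross-sections.}
Fix $L\ge1$ and let $n=n_j$ be the last generation with $L_n\ge L$. Then $n>m$ for large $j$. For $m\le k\le n$ put $\eta_k=L_k^{-1/12}$. Call $Q=I\times I'\in\QQ_k$ \emph{good} if $I$ and $I'$ are $L_k^{1/6}$-tame. By Lemma~\ref{lem:tame}(a), all but $O(\eta_k4^k)$ squares of $\QQ_k$ are good. From now on we only use squares contained in $Q_*$, and we write $Q^+=I^+\times(I')^+$.

Fix a smooth nondecreasing $\chi$ which equals $0$ on $(-\infty,-1]$ and $1$ on $[-\frac12,\infty)$. For $Q\in\QQ_k$ let $p_Q$ be the left endpoint of $I$, and set $\chi_Q(p)=\chi(4^k(p-p_Q))$. Choose a smooth $h_Q(a)\in[0,1]$ which is supported in the interior of $a(Q)$, equals $1$ at distance at least $\eta_k4^{-k}$ from the endpoints, and has $|h_Q'|\les4^k/\eta_k$. With $a=p+2q$, define
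\[
\sigma_Q(p,q)=2h_Q(a)\chi_Q'(p),\qquad\Sigma_k=\sum_{Q\in\QQ_k,\ Q\subset Q_*}\sigma_Q .
\]
Thus $\sigma_Q$ is a cross-section, just upstream of $Q$, of the streamlines passing through $Q$. It is supported in $Q^+$, and
\begin{equation}\label{eq:mass}
4^{-k}\le\int\sigma_Q\,dp\,dq=\int h_Q\,da=4^{-k}\big(3+O(\eta_k)\big).
\end{equation}
For large $j$, the map $(x,y)\mapsto(F(x),F(y))$ is a diffeomorphism from $(0,\pi)^2$ onto a neighborhood of $Q_*^+$. For $\sigma$ supported in $Q_*^+$ put
\[
[\sigma]=\int_{(0,\pi)^2}g_j\,\sigma(F(x),F(y))\,F'(x)F'(y)\,dx\,dy,\qquad\text{so that}\quad|[\sigma]|\le\norm\sigma_1 .
\]
We have $\eta_m\to0$ and $F\to f$ in $C^1$. Hence the factor multiplying $g_j$ in $[\Sigma_m]$ converges boundedly almost everywhere to $2\cdot\one_{a(Q_*)}(\psi)\chi'_{Q_*}(f(x))f'(x)f'(y)$, which vanishes on $K$. Therefore
\begin{equation}\label{eq:top}
[\Sigma_m]\to\int_{a(Q_*)}\bar g\,da .
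\end{equation}

\smallskip\noindent\emph{Step 2: all generations carry the same flux.}
For $Q\in\QQ_k$ with $m\le k<n$, sum over the four children $Q'$ of $Q$ to define
\[
\Phi_Q(p,q)=\sum_{Q'}h_{Q'}(a)\big(\chi_Q(p)-\chi_{Q'}(p)\big).
\]
On its support, $p-p_Q\in[-4^{-k},\frac58 4^{-k}]$ and $a\in a(Q)$. It follows that $\Phi_Q$ is supported in $Q^+$. Also $|\nabla\Phi_Q|\les4^k/\eta_k$. The derivative $Y=2\partial_p-\partial_q$ annihilates $a$, so \eqref{eq:tiling} gives
\[
\Big\|Y\Phi_Q-\sigma_Q+\sum_{Q'}\sigma_{Q'}\Big\|_1=\Big\|\sum_{Q'}h_{Q'}-h_Q\Big\|_{L^1(da)}\les\eta_k4^{-k}.
\]
Let $\Phi$ be the sum of $\Phi_Q$ over all good squares of generations $m\le k<n$. Omitting a square of generation $k$ costs $O(4^{-k})$ in the last estimate. Summing, we get
\begin{equation}\label{eq:telescope}
\norm{Y\Phi-\Sigma_m+\Sigma_n}_1\les\sum_{k\le n}\eta_k\les L^{-1/12}.
\end{equation}
For a given $a$, the squares with $h_{Q'}(a)\ne0$ are nested, and $\chi_Q\ge\chi_{Q'}$ when $Q'$ is a child of $Q$. By telescoping, $0\le\Phi\le1$.

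Let $\phi=\Phi(F(x),F(y))$ in the first quadrant and $\phi=0$ elsewhere. If $I\in\II_k$ is $L_k^{1/6}$-tame, Lemma~\ref{lem:tame}(b) gives $|U_I|\les2^{-k}$ and
\[
\int_{U_I}(F')^2\le|I^+|\sup_{U_I}F'\les L_k^{1/2}16^{-k}/\ell .
\]
The squares $Q^+$ of generation $k$ have disjoint interiors. So the part $\phi_k$ of $\phi$ which comes from generation $k$ satisfies
\[
\ell^2\norm{\nabla\phi_k}_2^2\les\ell^2\cdot4^k\cdot16^k\eta_k^{-2}\cdot2^{-k}\cdot L_k^{1/2}16^{-k}/\ell=\eta_k^{-2}L_k^{-1/2}=L_k^{-1/3}.
\]
Hence $\ell\norm{\nabla\phi}_2\les1$. Since $v_\ell\cdot\nabla\phi=F'(x)F'(y)\,(Y\Phi)(F(x),F(y))$, it follows from \eqref{eq:steady} that
\[
[Y\Phi]=\int g_j\,v_\ell\cdot\nabla\phi=\int R_j\cdot\nabla\phi-\int S_j\phi\to0 .
\]
By \eqref{eq:telescope},
\begin{equation}\label{eq:chain}
[\Sigma_m]=[\Sigma_n]+O(L^{-1/12})+o(1).
\end{equation}

\smallskip\noindent\emph{Step 3: the last generation.}
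Here $2^{-n}\le2L\ell$, and $C_L$ denotes constants which depend on $L$. For good $Q\in\QQ_n$ consider the two probability densities
\[
\alpha_Q=\frac{\sigma_Q(F(x),F(y))F'(x)F'(y)}{\int\sigma_Q},\qquad\alpha_Q'=\frac{\one_{K\cap\tilde Q}}{\lambda^24^{-n}}
\]
on the first quadrant. By Lemma~\ref{lem:tame}(b), both are bounded by $C_L\ell^{-2}$ and supported in a ball $D_Q$ of radius $C_L\ell$ centered in $\tilde Q$. These balls have overlap at most $C_L$. By Poincar\'e's inequality,
\[
\sum_{Q\text{ good}}4^{-n}\Big|\int g_j(\alpha_Q-\alpha_Q')\Big|\le C_L\sum_{Q\text{ good}}\ell\int_{D_Q}|\nabla g_j|\le C_L\,\ell\norm{\nabla g_j}_2\to0 .
\]
The other squares have total weight $O(\eta_n)$. Using \eqref{eq:mass}, we obtain
\[
[\Sigma_n]=\frac3{\lambda^2}\int_{K\cap\tilde Q_*}g_j+O(L^{-1/12})+o(1).
\]
Combine this with \eqref{eq:top} and \eqref{eq:chain}. Letting $j\to\infty$ and then $L\to\infty$ gives \eqref{eq:goal}.
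\end{proof}

\section{Undoing the heat flow}\label{sec:freeze}

Proposition~\ref{prop:contact} is about a fixed drift $v_\ell$, and tolerates errors of size $o(\ell)$ in $L^2$. The drift in \eqref{eq:scalar} changes by more than this, because the narrow jets in the gaps spread under diffusion. We now construct a Lipschitz velocity which follows the spreading. In this section $F(\tau,\cdot)=e^{\tau\partial_x^2}f$, and primes denote derivatives in $x$.

\begin{lemma}\label{lem:xi}
For all small $\ell$ there is a smooth function $\xi(\tau,x)$ on $[\ell^2,2\ell^2]\times\T$ such that, for each $\tau$,
\begin{equation}\label{eq:xi}
\norm{\xi'}_\infty\les\ell^{-2},\qquad\norm\xi_2\les\ell^{-1},\qquad\norm{\partial_\tau F'+(\xi F')'}_2\les\ell^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
We work on $\R$, with gaps and intervals extended by reflection and periodicity. Norms are taken over one period. For $k\ge k_0$, any two gaps of generation at most $k$ are separated by an interval of generation $k+1$. So their distance is at least $\lambda2^{-k-1}$.

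Put $\delta_k=\ell L_k^{1/10}$. Let $n$ be the last generation with $L_n\ge L_*$, where the constant $L_*\ge1$ is so large that $4\delta_k<\lambda2^{-k-1}$ for $k\le n$. Gaps of generation $k_0\le k\le n$ will be called \emph{resolved}.

\smallskip\noindent\emph{Step 1: a single gap.}
For a resolved gap $G$ let $\beta_G=e^{\tau\partial_x^2}(f'\one_G)$ and $\xi_G=-\beta_G'/\beta_G$. Then $\partial_\tau\beta_G+(\xi_G\beta_G)'=0$. Let $s$ be a random variable with density proportional to $e^{-(x-s)^2/4\tau}|f'(s)|\one_G(s)$. Differentiating the heat kernel gives
\[
\xi_G(x)=\frac{x-\mathbb Es}{2\tau},\qquad\xi_G'(x)=\frac1{2\tau}-\frac{\operatorname{Var}s}{4\tau^2}\le\frac1{2\tau}.
\]
The tent $|f'|\one_G$ is log-concave. The convolution of two log-concave functions is log-concave~\cite{Pre}, so $\xi_G'\ge0$.

Let $x$ be an endpoint of $G$. The ratio $|f'(s)|\one_G(s)/|s-x|$ is nonincreasing as $s$ moves from $x$ into and beyond $G$. Hence $\mathbb E|s-x|$ is at most the mean of the density proportional to $re^{-r^2/4\tau}$ on $r>0$, which is $O(\ell)$. So $|\xi_G|\les\ell^{-1}$ at both endpoints, and by monotonicity on all of $G$. We conclude that
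\begin{equation}\label{eq:xiG}
|\xi_G'|\le\ell^{-2},\qquad|\xi_G|\les\ell^{-2}\big(\ell+\dist(\cdot,G)\big).
\end{equation}

\smallskip\noindent\emph{Step 2: patching.}
For a resolved gap $G$ of generation $k$, let $Z_G$ be its $2\delta_k$-neighborhood. Choose a cutoff $\chi_G$ supported in $Z_G$, equal to $1$ within distance $\delta_k$ of $G$, and with $|\chi_G'|\les\delta_k^{-1}$. Call $G$ \emph{free} if $Z_G$ does not meet $Z_{G'}$ for any resolved gap $G'$ of earlier generation. The sets $Z_G$ of free gaps are pairwise disjoint. Define
\[
\xi=\sum_{G\text{ free}}\chi_G\xi_G,\qquad\omega=1+\sum_{k=k_0}^n\ \sum_{G\text{ of generation }k}L_k^{1/10}\one_{Z_G\setminus G}.
\]
By \eqref{eq:xiG} we have $|\xi'|\les\ell^{-2}$ and $|\xi|\les\omega/\ell$. Since $2^k\delta_k=L_k^{-9/10}$,
\[
\norm\omega_4\les1+\sum_{k\le n}L_k^{1/10}L_k^{-9/40}\les1 .
\]
This proves the first two bounds in \eqref{eq:xi}.

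Few gaps fail to be free. If $G$ has generation $k$ and is not free, it lies within $4\delta_i$ of a resolved gap of generation $i<k$. This forces $\delta_i\gtrsim2^{-k}$, that is, $L_i\gtrsim L_k^{10}$. Each gap of such a generation $i$ is this close to $O(2^k\delta_i)$ gaps of generation $k$. So the number of gaps of generation $k$ per period which are not free is at most a constant times
\begin{equation}\label{eq:notfree}
\sum_{i:\,L_i\gtrsim L_k^{10}}2^i2^k\delta_i\les2^kL_k^{-9}.
\end{equation}

\smallskip\noindent\emph{Step 3: the remainder.}
For a solution $\beta$ of the heat equation put
\[
\TT\beta=\partial_\tau\beta+(\xi\beta)'=\beta''+\xi\beta'+\xi'\beta .
\]
We split $F'$ according to the gaps on which its initial value is supported.

Let $G$ be resolved, of generation $k$, and put $d_G=\dist(\cdot,G)/\ell$. Since $\int_G|f'|\le4^{-k}$, the Gaussian bounds on the heat kernel give
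\[
|\TT\beta_G|\les4^{-k}\ell^{-3}\omega\,e^{-d_G^2/16}=\ell^{-1}L_k^2\,\omega\,e^{-d_G^2/16}.
\]
Gaps of generation $k$ are more than $\ell$ apart, so the sum of $e^{-d_G^2/32}$ over them is bounded. If $G$ is free, then $\TT\beta_G=0$ where $d_G\le L_k^{1/10}$. The free gaps of generation $k$ therefore contribute $O(\ell^{-1}L_k^2\exp(-L_k^{1/5}/32))$ in $L^2$.

By \eqref{eq:notfree}, the sum of $e^{-d_G^2/16}$ over the other gaps of generation $k$ has integral $O(L_k^{-9})$. Its $L^4$ norm is then $O(L_k^{-9/4})$. By H\"older's inequality these gaps contribute $O(\ell^{-1}L_k^{-1/4})$ in $L^2$. Both contributions sum over $k\le n$ to $O(\ell^{-1})$.

Next let $\beta$ come from all gaps of generation greater than $n$. Its initial value is supported in the intervals of generation $n+1$. These have length comparable to $\ell$, and each carries mass $4^{-n-1}\les\ell^2$. Hence $|\beta|\les\ell$, $|\beta'|\les1$ and $|\beta''|\les\ell^{-1}$. So $|\TT\beta|\les\omega/\ell$.

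Finally let $\beta$ come from the gaps of generation less than $k_0$. Its initial value is Lipschitz, so $|\beta'|\les1$ and $|\beta''|\les\ell^{-1}$. The initial value also vanishes on each resolved gap $G$. Hence $|\beta|\les\ell+\dist(\cdot,G)\les\ell\omega$ on $Z_G$, and so on the support of $\xi$. Again $|\TT\beta|\les\omega/\ell$. Adding the three parts proves the last bound in \eqref{eq:xi}.
\end{proof}

\section{Relaxation of the scalar}\label{sec:relax}

We now prove Proposition~\ref{prop:main}. The solution of \eqref{eq:scalar} is smooth for $t>0$ and obeys the maximum principle and the energy identity
\begin{equation}\label{eq:energy}
\norm{\theta(t)}_2^2+2\nu\int_0^t\norm{\nabla\theta}_2^2\,ds=\norm{\theta_0}_2^2 .
\end{equation}

\subsection{Flux functions persist}
Let $\Omega$ be a cell, so that $\psi(\Omega)$ is an open interval. For $\gamma\in C_c^\infty(\psi(\Omega))$ put
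\begin{equation}\label{eq:Gamma}
\Gamma(t)=\gamma(\psi_{\sqrt{\nu t}})\,\one_\Omega .
\end{equation}
When $\nu t>0$ is small, depending only on the support of $\gamma$, this function vanishes near $\partial\Omega$ and is smooth. It satisfies
\begin{equation}\label{eq:Gammaeq}
(\partial_t+v_{\sqrt{\nu t}}\cdot\nabla-\nu\Delta)\Gamma=-\nu\,\gamma''(\psi_{\sqrt{\nu t}})\,|\nabla\psi_{\sqrt{\nu t}}|^2\one_\Omega .
\end{equation}
The right side is $O(\nu)$. Hence the solution of \eqref{eq:scalar} with datum $\Gamma(0)$ converges to $\Gamma(0)$ as $\nu\to0$, at each fixed time. Such data span a dense subspace of the flux functions. By \eqref{eq:energy}, the same convergence holds in $L^2$ for the datum $\Pi\theta_0$. By linearity we may assume from now on that
\[
\Pi\theta_0=0,\qquad|\theta_0|\le1 .
\]

We record a quantitative consequence of \eqref{eq:Gammaeq}. Since $F'$ is bounded and $F$ is monotone on $[0,\pi]$, a change of variables in $x$ or in $y$ shows that for every function $\rho$ of one variable
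\begin{equation}\label{eq:coarea}
\int_{\T^2}|\rho(\psi_\ell)|\,|\nabla\psi_\ell|^2\les\norm\rho_{L^1(\R)} .
\end{equation}
By \eqref{eq:scalar} and \eqref{eq:Gammaeq},
\[
\frac d{dt}\int\theta\,\Gamma=-2\nu\int\nabla\theta\cdot\nabla\Gamma-\nu\int_\Omega\theta\,\gamma''(\psi_{\sqrt{\nu t}})|\nabla\psi_{\sqrt{\nu t}}|^2 .
\]
We have $\int\theta_0\Gamma(0)=0$ because $\Pi\theta_0=0$. Thus \eqref{eq:energy} and \eqref{eq:coarea} give
\begin{equation}\label{eq:dual}
\Big|\int\theta(t)\Gamma(t)\Big|\les\sqrt{\nu t}\,\norm{\gamma'}_2+\nu t\norm{\gamma''}_1 .
\end{equation}

\subsection{A window with little dissipation}
Suppose the proposition fails. The norm $\norm{\theta^\nu(t)}_2$ is nonincreasing in $t$. So there are $c_0>0$ and $0<\nu_j\le4^{-j}/j$ such that $\theta=\theta^{\nu_j}$ satisfies
\begin{equation}\label{eq:contra}
\norm{\theta(t)}_2\ge c_0\qquad\text{for }0\le t\le4^j .
\end{equation}
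By \eqref{eq:energy}, one of the intervals $[2^i,2^{i+1}]$ with $j\le i<2j$ carries dissipation $O(1/j)$. This interval contains at least $2^{i-1}/T_j$ disjoint windows of length $T_j=j^{1/4}$. Let $[t_j,t_j+T_j]$ be the one with the least dissipation, and write $\avg\cdot$ for the time average over it. Dropping the index from $\nu_j$, put $\ell^2=\nu t_j$. Then
\begin{equation}\label{eq:window}
\ell\to0,\qquad t_j\ge2^j,\qquad\ell^2\avg{\norm{\nabla\theta}_2^2}\les1/j .
\end{equation}

For $t$ in the window, $\nu t\in[\ell^2,2\ell^2]$. With $\xi$ from Lemma~\ref{lem:xi}, let $X(t,x)$ solve
\[
\partial_tX=\nu\,\xi(\nu t,X),\qquad X(t_j,x)=x .
\]
Put $\XX=(X(t,x),X(t,y))$, $J=X'(x)X'(y)$ and $\tth=\theta\circ\XX$. Since $\nu/\ell^2=1/t_j$, the bounds \eqref{eq:xi} give
\begin{equation}\label{eq:X}
|X'-1|\les T_j/t_j,\qquad|\partial_tJ|\les1/t_j,\qquad\norm{\partial_t\XX}_2\les\ell/t_j .
\end{equation}
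In particular the last bound in \eqref{eq:window} also holds for $\tth$.

Let $A=\operatorname{diag}(X'(y),X'(x))$ and $\tilde v=A\,(v_{\sqrt{\nu t}}\circ\XX)$. In the new variables \eqref{eq:scalar} becomes
\begin{equation}\label{eq:frozen}
\partial_t(J\tth)+v_\ell\cdot\nabla\tth=\div R,\qquad R=(v_\ell-\tilde v)\tth+A\big(\tth\,\partial_t\XX+\nu(\nabla\theta)\circ\XX\big).
\end{equation}
The components of $\tilde v$ are constant multiples of $X'F'(\nu t,X)$, evaluated at $y$ and at $x$. We have
\[
\partial_t\big(X'F'(\nu t,X)\big)=\nu X'\,\big(\partial_\tau F'+(\xi F')'\big)(\nu t,X),
\]
and $\tilde v=v_\ell$ at $t=t_j$. By \eqref{eq:xi}, $\norm{\tilde v-v_\ell}_2\les\ell T_j/t_j$. Together with \eqref{eq:window} and \eqref{eq:X}, this yields
\begin{equation}\label{eq:R}
\avg{\norm R_2^2}^{1/2}\les\ell\,T_j/t_j .
\end{equation}

Multiplying \eqref{eq:frozen} by $2\tth$ gives
\[
\partial_t(J\tth^2)+\tth^2\partial_tJ+v_\ell\cdot\nabla\tth^2=2\div(\tth R)-2R\cdot\nabla\tth .
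\]
Average this identity and \eqref{eq:frozen} over the window. The averages of $\partial_t(J\tth)$ and $\partial_t(J\tth^2)$ are $O(1/T_j)$. By \eqref{eq:window}, \eqref{eq:X} and \eqref{eq:R}, the sequences $\langle\tth\rangle$ and $\langle\tth^2\rangle$ are almost steady. Hence so are the mean and the variance
\[
\Theta_j=\langle\tth\rangle,\qquad V_j=\langle\tth^2\rangle-\Theta_j^2\ge0 .
\]
We show that $\int V_j\to0$ and $\int\Theta_j^2\to0$. Then $\langle\norm\theta_2^2\rangle\les\int(V_j+\Theta_j^2)\to0$, which contradicts \eqref{eq:contra}.

\subsection{The variance vanishes}
Fix $M\ge1$ and choose $n$ with $\ell\le2^{-n}<2\ell$. Let $U\subset\T$ be the union of the intervals $\tilde I$, over $M$-tame $I\in\II_n$, and of their reflections. Put
\[
\chi(x,y)=\big(1-\dist(x,U)/\ell\big)_+\big(1-\dist(y,U)/\ell\big)_+ .
\]
Then $|\nabla\chi|\les\ell^{-1}$. By Lemma~\ref{lem:tame}, $|v_\ell|\les M\ell$ on the support of $\chi$, and $\chi=1$ on $K$ outside a set of measure $O(M^{-1/2})$.

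For $s,t$ in the window let $d=\tth(t)-\tth(s)$. Testing \eqref{eq:frozen} with $\chi^2d$ gives
\[
\Big|\frac d{dt}\int J\chi^2d^2\Big|\les\frac1{t_j}+M\ell\|\nabla\tth(t)\|_2+\norm{R(t)}_2\big(\ell^{-1}+\|\nabla\tth(t)\|_2+\|\nabla\tth(s)\|_2\big).
\]
Integrate from $s$ to $t$, and then average over both variables. The double average of $d^2$ is $2V_j$, so
\[
\int\chi^2V_j\les T_j\big(t_j^{-1}+Mj^{-1/2}+T_jt_j^{-1}\big)\to0 .
\]
Hence $\limsup_j\int_KV_j\les M^{-1/2}$ for every $M$, and every weak-$*$ limit point of $V_j$ vanishes on $K$. By Proposition~\ref{prop:contact} it is a flux function, so by Lemma~\ref{lem:flux}(a) it is zero. Thus $\int V_j\to0$.

\subsection{The mean vanishes}
We must rule out that $\Theta_j$ oscillates rapidly from one streamline to the next. We do this by approximating it with a function of the form \eqref{eq:Gamma}.

Let $\Omega$ be a cell and $a_0\in\psi(\Omega)$. The level set $\{\psi=a_0\}\cap\Omega$ contains a point where $f'(y)\ne0$. Near this point, $(x,a)=(x,\psi_\ell)$ are coordinates which converge in $C^1$ to $(x,\psi)$. For large $j$ they cover a fixed neighborhood of a closed rectangle $N\times N'$, where $N'\subset\psi(\Omega)$ is a neighborhood of $a_0$. In these coordinates $v_\ell\cdot\nabla$ is the Jacobian times $\partial_x$. So $\Theta_j$ becomes a function $\hat\Theta$ with
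\[
\partial_x\hat\Theta=\div\hat R+\hat S,\qquad\ell\|\nabla\hat\Theta\|_2+\ell^{-1}\|\hat R\|_2+\|\hat S\|_1\to0 .
\]
Let $\Theta^*$ be the mollification of $\hat\Theta$ at scale $\ell$. Then $\hat\Theta-\Theta^*$ and $\partial_x\Theta^*$ tend to zero in $L^1(N\times N')$. Define $h_j(a)$, for $a\in N'$, as the average of $\Theta^*(\cdot,a)$ over $N$. It follows that
\begin{equation}\label{eq:h}
\|\hat\Theta-h_j\|_{L^1(N\times N')}\to0,\qquad\norm{h_j}_\infty+\ell\|h_j'\|_\infty\les1,\qquad\ell\|h_j'\|_2+\ell^2\|h_j''\|_2\to0 .
\end{equation}

Fix a smooth $\zeta$ supported in the interior of $N'$, and put
\[
G_j=\zeta(\psi_\ell)\one_\Omega,\qquad H_j=(\zeta h_j)(\psi_\ell)\one_\Omega .
\]
Both are annihilated by $v_\ell\cdot\nabla$. By \eqref{eq:coarea} and \eqref{eq:h}, both are almost steady. Hence so is $(G_j\Theta_j-H_j)^2$. Any weak-$*$ limit point of this sequence is a flux function which vanishes outside $\Omega\cap\psi^{-1}(N')$. By \eqref{eq:h} it also vanishes on the coordinate rectangle, and so for almost every value of $\psi$ in $N'$. It is therefore zero by Lemma~\ref{lem:flux}(a). Thus $G_j\Theta_j-H_j\to0$ in $L^2$.

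Define $\Gamma$ by \eqref{eq:Gamma} with $\gamma=\zeta^2h_j$. Then $\Gamma(t_j)=G_jH_j$, and so
\begin{equation}\label{eq:pair}
\int G_j^2\Theta_j^2=\int\Theta_j\Gamma(t_j)+o(1).
\end{equation}
In the window, $|\nabla\Gamma|\les\ell^{-1}$ by \eqref{eq:h}. Since $|\Delta\psi_{\sqrt{\nu t}}|\les\ell^{-1}$ there, we also have $|\partial_t\Gamma|\les\nu\ell^{-2}=1/t_j$. By \eqref{eq:X}, $\norm{J\,\Gamma(t)\circ\XX-\Gamma(t_j)}_2\les T_j/t_j$. Changing variables back,
\[
\int\Theta_j\Gamma(t_j)=\avg{\int\tth\,\Gamma(t_j)}=\avg{\int\theta(t)\Gamma(t)}+o(1).
\]
The right side tends to zero by \eqref{eq:dual} and \eqref{eq:h}, because $\nu t\le2\ell^2$.

By \eqref{eq:pair}, $\Theta_j\to0$ in $L^2$ on a neighborhood of the level set $\{\psi=a_0\}\cap\Omega$. Countably many such neighborhoods cover almost all of $\T^2$, and $|\Theta_j|\le1$. Hence $\int\Theta_j^2\to0$. This completes the proof of Proposition~\ref{prop:main}.\qed

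\section{Proof of Theorem~\ref{thm:main}}\label{sec:final}

For $f_0(x)=\frac12(1-\cos x)$, the planar part of $W$ in \eqref{eq:W} is $\frac12(2f_0'(y),-f_0'(x))$. By Lemma~\ref{lem:approx} there is an admissible $f$ such that
\[
W_\eps=\big(\tfrac12v,\,W_3\big)
\]
is within $\eps$ of $W$ in $L^2$. This field is divergence free, has zero mean, and lies in $C^\alpha$ for all $\alpha<1$.

The data \eqref{eq:data} correspond to $z_0^+=2W_\eps$ and $z_0^-=\theta_0e_3$ with $\theta_0=-2b$. Let $\theta^\nu$ solve \eqref{eq:scalar}. By \eqref{eq:reduced},
\begin{equation}\label{eq:sol}
u^\nu=e^{\nu t\Delta}W_\eps+\tfrac12\theta^\nu e_3,\qquad B^\nu=e^{\nu t\Delta}W_\eps-\tfrac12\theta^\nu e_3
\end{equation}
solves \eqref{eq:MHD}. This solution is bounded, is smooth for $t>0$, and satisfies the energy equality. It is the only Leray--Hopf solution, by the usual weak-strong argument. Indeed, the difference $w=(w^+,w^-)$ between it and any other, in Els\"asser variables, obeys $\norm{w(t)}_2^2\le C\nu^{-1}\norm{(z^+,z^-)}_{L^\infty}^2\int_0^t\norm w_2^2\,ds$.

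\smallskip\noindent\emph{Proof of (i).}
The function $\psi$ and all four cells are invariant under $x\mapsto-x$. So flux functions are even in $x$, and $\Pi\theta_0=0$. By Proposition~\ref{prop:main} there are $T$ and $\nu_0$ such that $\norm{\theta^\nu(T)}_{L^2(\T^3)}\le\delta/2$ for all $\nu\le\nu_0$. By \eqref{eq:energy} the same bound holds for all $t\ge T$. Choose $c$ so that $\norm{e^{\tau\Delta}W_\eps-W_\eps}_{L^2}\le\delta/4$ for $\tau\le c$. Then (i) follows from \eqref{eq:sol}.

\smallskip\noindent\emph{Proof of (ii).}
A field $B=(\partial_y\varphi,-\partial_x\varphi,B_3)$ of zero mean which is independent of $x_3$ has
\begin{equation}\label{eq:hel}
\HH(B)=2\int_{\T^3}\varphi B_3\,dx .
\end{equation}
For both $W_\eps$ and $B_0$ we may take $\varphi=\psi/2$, which is even in $x$. Hence $\HH(B_0)=\HH(W_\eps)$. By \eqref{eq:balance} and the Cauchy--Schwarz inequality, $|\HH(B^\nu(t))-\HH(B_0)|\les\EE(0)\sqrt{\nu t}$.

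By \eqref{eq:woltjer}, the quadratic form $\norm B_{L^2}^2-\HH(B)$ is nonnegative and at most $2\norm B_{L^2}^2$. It vanishes at $W$, so it takes the same value at $W_\eps$ as at $W_\eps-W$. This value is at most $2\eps^2$.

\smallskip\noindent\emph{Proof of (iii).}
For fixed $T$ we have $\nu\int_0^T\norm{\nabla e^{\nu t\Delta}W_\eps}_{L^2}^2dt\to0$. By \eqref{eq:sol} and \eqref{eq:energy}, with all norms taken on $\T^3$,
\[
\nu\int_0^T\norm{\nabla B^\nu}_{L^2}^2dt=\frac\nu4\int_0^T\norm{\nabla\theta^\nu}_{L^2}^2dt+o(1)=\frac12\norm b_{L^2}^2-\frac18\norm{\theta^\nu(T)}_{L^2}^2+o(1).
\]
The same holds for $u^\nu$. Proposition~\ref{prop:main} finishes the proof.\qed

\begin{remark}\label{rem:general}
Formula \eqref{eq:sol} holds for every bounded $b$ of zero mean. By Proposition~\ref{prop:main}, in the limit $\nu\to0$ followed by $t\to\infty$, the solution converges in $L^2$ to $(W_\eps-\Pi b\,e_3,\,W_\eps+\Pi b\,e_3)$. The total energy dissipated is $\norm{b-\Pi b}_{L^2}^2$. It is positive exactly when $b$ is not constant on the magnetic surfaces.
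\end{remark}

\begin{remark}\label{rem:lip}
If $z_0^+$ is Lipschitz in \eqref{eq:reduced}, then $\norm{\nabla\theta(t)}_2\le e^{Ct}\norm{\nabla\theta_0}_2$ uniformly in $\nu$. By density and \eqref{eq:energy}, $\nu\int_0^T\norm{\nabla\theta}_2^2\,dt\to0$ for every $\theta_0\in L^2$ and every $T$.
\end{remark}

\begin{remark}
Since $z^+$ converges strongly, every weak-$*$ limit of $(u^\nu,B^\nu)$ is a bounded weak solution of ideal MHD. By Theorem~\ref{thm:main} it conserves helicity and tends to $(W_\eps,W_\eps)$ in $L^2$ as $t\to\infty$.

Other weak solutions with the same data do not relax. The operator $v\cdot\nabla$ with domain $C^1(\T^2)$ is skew-symmetric on $L^2$ and anticommutes with the reflection $x\mapsto-x$. Its deficiency indices are therefore equal, and it has a skew-adjoint extension. The corresponding group yields a weak solution $\theta\in C_tL^2$ of the transport equation for which $\norm\theta_2$ and $\int\psi\theta$ are constant. Together with $z^+=2W_\eps$, and by \eqref{eq:hel}, this is a weak solution of ideal MHD which conserves energy, cross helicity and magnetic helicity. For $b\neq0$ it is not a limit of $(u^\nu,B^\nu)$.
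\end{remark}

\appendix
\section{Construction of admissible profiles}\label{app}

\begin{lemma}\label{lem:approx}
Let $f_0(x)=\frac12(1-\cos x)$. For every $\eps>0$ there is an admissible $f$ with $\norm{f'-f_0'}_{L^2(0,\pi)}\le\eps$.
\end{lemma}

\begin{proof}
Take $k_0$ large, and put $\lambda=2^{-k_0-1}$ and $l_k=\lambda2^{-k}(1+\frac1{k+1})$. Then $l_{k_0}\le4^{-k_0}$. Since $f_0'\le\frac12$, for each $I\in\II_{k_0}$ we can choose a closed interval $\tilde I\subset f_0^{-1}(I)$ of length $l_{k_0}$. We arrange that the first contains $0$ and the last contains $\pi$.

Inductively, remove from each interval of length $l_k$ the central gap of length
\[
w_k=l_k-2l_{k+1}=\frac{\lambda2^{-k}}{(k+1)(k+2)} .
\]
This defines $E$. Set $f'=0$ on $E$, and define $f'$ on these gaps by Definition~\ref{def:adm}(b). On a gap of generation $k$, this tent has integral $\frac124^{-k}$, which is the length of the corresponding gap of $\CC$. Its height is $4^{-k}/w_k$, which tends to zero and is at most an absolute constant times $k_0^2$. Hence $f'$ is continuous on each $\tilde I$, and $\int_{\tilde I}f'=|I|$.

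Each interval $G$ between two consecutive $\tilde I$ contains exactly one set $G_0$ which is the preimage under $f_0$ of a gap of $\CC$ of generation less than $k_0$. On $G$ choose $f'$ as in Definition~\ref{def:adm}(c), vanishing at the endpoints, with the same integral as $f_0'\one_{G_0}$ and as close to it in $L^2$ as we wish. The primitive $f$ with $f(0)=0$ is then admissible. Up to an arbitrarily small error,
\[
\norm{f'-f_0'}_{L^2}^2\le2\sum_{I\in\II_{k_0}}\Big(\int_{\tilde I}(f')^2+\int_{f_0^{-1}(I)}(f_0')^2\Big)\le Ck_0^2\sum_{I\in\II_{k_0}}|I|=Ck_0^22^{-k_0},
\]
with an absolute constant $C$. This tends to zero as $k_0\to\infty$.
\end{proof}

\end{document}
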